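\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newenvironment{claim}[1]{\par\medskip\noindent{\bf #1}\ \itshape}{\par\medskip}
\newenvironment{pf}{\par\noindent{\it Proof.}\ }{\hfill$\Box$\par\medskip}

\begin{document}

\title{Inverse scattering in a bounded domain over a finite time interval:
a single point on the graph of the response operator determines the potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the wave equation with an unknown potential in a bounded three dimensional
body, initially at rest. One explicit input is applied, namely the Neumann trace of a
spherical pulse which Ikehata introduced in the enclosure method. We show that the
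corresponding Dirichlet data over a finite time interval determine the whole potential,
with Lipschitz stability if the boundary is smooth. The potential is an arbitrary
bounded measurable function supported in a convex subset of the body. No smallness,
sign, symmetry or genericity is assumed. The observation time depends on the geometry
and on a bound for the potential. The key observation is that, because of the
reflecting outer boundary, the response to a diverging spherical wave also encodes the
response to the converging one.

\noindent AMS: 35R30, 35L05

\noindent KEY WORDS: single measurement, response operator, coefficient inverse problem,
wave equation, Lipschitz stability, Carleman estimate.
\end{abstract}

\section{Introduction}

The aim of this paper is to find out how much of a medium is encoded in one point on
the graph of its response operator. In \cite{Ik} Ikehata proposed a natural Neumann
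input, generated by a ball outside the body, and extracted from the response the
distance between the ball and a sound-hard obstacle. We prove that, when the medium is
described by a potential, the same input yields the {\it entire} medium.

Let $\Omega\subset\R^3$ be a bounded domain with Lipschitz boundary and outer unit
normal $\nu$. Let $K$ be a compact convex subset of $\Omega$. For $M>0$ put
$$
\mathcal Q(M)=\{q\in L^\infty(\R^3;\mathbb C)\mid \supp q\subset K,\ \|q\|_{L^\infty}\le M\}.
$$
If $\Omega$ is convex, every bounded measurable function with compact support in
$\Omega$ lies in such a class. We consider
$$
\left\{
\begin{array}{ll}
(\partial_t^2-\Delta+q)u=0 & \text{in }\Omega\times\,]0,\infty[,\\[1mm]
u(x,0)=\partial_tu(x,0)=0 & \text{in }\Omega,\\[1mm]
\partial_\nu u=f & \text{on }\partial\Omega\times\,]0,\infty[.
\end{array}\right.
\eqno(1.1)
$$
The map $f\mapsto u|_{\partial\Omega\times]0,\infty[}$ is the response operator.

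\medskip\noindent{\bf Problem.} Fix one input $f$, independent of $q$. Do the values of
$u$ on $\partial\Omega\times\,]0,T[$, for some finite $T$, determine $q$? If so, is the
determination stable?
\medskip

We use the input of \cite{Ik} without change. Let $B$ be any open ball, with centre $p$
and radius $\eta$, such that $\overline B\cap\overline\Omega=\emptyset$. Let $v_B$ solve
$$
(\partial_t^2-\Delta)v_B=0\ \text{ in }\R^3\times\,]0,\infty[,\quad v_B(x,0)=0,\quad
\partial_tv_B(x,0)=\max(\eta-|x-p|,0),
$$
and set
$$
f_B=\partial_\nu v_B\quad\text{on }\partial\Omega\times\,]0,\infty[.\eqno(1.2)
$$
By Huygens' principle $f_B$ is a pulse of finite duration. The solution of (1.1) with
$f=f_B$ is $u_q=v_B+z_q$, where $z_q$ is the finite energy solution of
$(\partial_t^2-\Delta+q)z_q=-qv_B$ with zero initial and Neumann data. We compare two
responses by means of
$$
\mathcal D_T(q_1,q_2)=\|\partial_t^3(u_{q_1}-u_{q_2})\|_{L^2(\partial\Omega\times]0,T[)}.
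$$
The three derivatives compensate for the smoothness of the pulse; see (2.2). The main
result is the following.

\begin{claim}{Theorem 1.1.}
Let $M>0$.

{\rm(i)} There exists a finite $T=T(\Omega,K,B,M)$ such that, if
$q_1,q_2\in\mathcal Q(M)$ and $u_{q_1}=u_{q_2}$ on $\partial\Omega\times\,]0,T[$, then
$q_1=q_2$.

{\rm(ii)} If $\partial\Omega$ is $C^\infty$, there exist finite $T$ and $C$, depending
only on $\Omega,K,B,M$, such that
$$
\|q_1-q_2\|_{H^{-1}(\R^3)}\le C\,\mathcal D_T(q_1,q_2)
\quad\text{for all }q_1,q_2\in\mathcal Q(M).\eqno(1.3)
$$

{\rm(iii)} Let $\Gamma$ be a nonempty open subset of $\partial\Omega$. If
$q_1,q_2\in\mathcal Q(M)$ and $u_{q_1}=u_{q_2}$ on $\Gamma\times\,]0,\infty[$, then
$q_1=q_2$.
\end{claim}

Thus one point on the graph determines the whole response operator. The problem is
formally determined, since the data and the unknown both depend on three variables. In
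(iii) no a priori bound is involved, because $M$ is arbitrary. The right-hand side of
(1.3) is finite; see Remark 2.2. The numbers $T$ and $C$ come from a compactness argument
and are not explicit.

Two corollaries follow. The first concerns a penetrable obstacle of arbitrary shape.

\begin{claim}{Corollary 1.1.}
Let $q_j\in\mathcal Q(M)$ and $D_j=\{q_j\ne0\}$, $j=1,2$. Under the hypothesis of
Theorem 1.1 {\rm(i)}, $D_1=D_2$ up to a null set. If $\partial\Omega$ is $C^\infty$,
$|q_j|\ge1/M$ on $D_j$ and $\|q_j\|_{BV(\R^3)}\le M$, then, with $T$ as in {\rm(1.3)},
the volume of the symmetric difference of $D_1$ and $D_2$ is at most
$C\,\mathcal D_T(q_1,q_2)^{1/2}$.
\end{claim}

The second concerns an acoustic medium with unit speed and unknown density.

\begin{claim}{Corollary 1.2.}
Consider $\gamma\partial_t^2u-\nabla\cdot(\gamma\nabla u)=0$ in $\Omega$, with zero
initial data and Neumann data $f_B$. Suppose that $\gamma=1$ outside $K$,
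$\gamma\ge1/M$ and $\|\gamma\|_{W^{2,\infty}(\Omega)}\le M$. There exists a finite
$T=T(\Omega,K,B,M)$ such that $u|_{\partial\Omega\times]0,T[}$ determines $\gamma$ in
this class.
\end{claim}

\subsection{Comparison with previous results}

It is classical that the whole response operator determines a potential \cite{RSy}; see
also the boundary control method \cite{Be}. For a single measurement, the method of
Bukhgeim and Klibanov \cite{BK} gives uniqueness and Lipschitz stability \cite{IY,SU}.
It requires an initial state which vanishes nowhere in the region to be examined, so it
does not cover a body at rest.

For a medium at rest, uniqueness from one specially constructed source was proved by
Helin, Lassas and Oksanen \cite{HLO} for classes of metrics, and by Feizmohammadi and
Kian \cite{FK} for time dependent potentials. Those sources superpose infinitely many
probing signals, whose responses are then separated. One random input suffices for
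finite dimensional classes of unknowns in several problems \cite{ASS}.

For one plane wave or one point source in free space, uniqueness is a long-standing
question; see the account in \cite{RS1}. There are results for small or generic
potentials \cite{St} and for symmetric or controlled perturbations \cite{RS1,RS2}.
Klibanov, Li and Niu \cite{KLN} recently obtained Lipschitz stability with one point
source for smooth potentials of one sign, in a model where time derivatives are replaced
by finite differences.

The closest result is due to Rakesh and Salo \cite{RS1}. They showed that {\it two}
measurements in free space determine an arbitrary smooth compactly supported potential.
One can use two opposite plane waves, with Lipschitz stability, or a point source and an
incoming spherical wave. They glue the two waves along their common characteristic
surface and run the Bukhgeim--Klibanov argument from that surface. We use this idea in
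Subsection 2.2, localized at a convex surface in the manner of \cite{SU}.

Theorem 1.1 needs one measurement and no smoothness of $q$. It concerns a body with a
reflecting boundary, and it does not settle the free space problem. Its proof adds two
ingredients to those just mentioned.

The first supplies the missing second wave. The Laplace transform of $f_B$ is entire,
and the Neumann resolvent of a bounded domain is meromorphic and even in the Laplace
variable. Continuation of the data to the left half-plane therefore gives the
anticausal solution, which is the time reverse of the response to a converging wave.
Continuation of a single response is an old way of obtaining spectral data when all
modes are excited \cite{P}. Here nothing is assumed about multiplicities or about which
modes are excited.

The second is a compactness theorem for the causal wave alone (Proposition 2.3). It
reduces the observation time to a finite one and gives (1.3). The difficulty is that
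waves reflected by $\partial\Omega$ may focus in $K$. We control them by a bilinear
restriction estimate. The use of such estimates to detect concentration is borrowed
from the theory of dispersive equations; see \cite{BV}.

\section{Proof of Theorem 1.1 and Corollaries}

We take $p=0$ and write
$$
r=|x|,\qquad s=t-r,\qquad \Box=\partial_t^2-\Delta,\qquad L=\partial_r+1/r.
$$
In the coordinates $(x,s)$ we have
$$
\Box=2\partial_sL-\Delta.\eqno(2.1)
$$
The Heaviside function is denoted by $H$, the bilinear pairing by $\la\cdot,\cdot\ra$,
and the norm of $H^{-j}(\R^3)$ by $\|\cdot\|_{-j}$. We also write
$\la k\ra=(1+|k|^2)^{1/2}$. Fix a compact convex set $K_1\subset\Omega$ whose interior
$K_1^\circ$ contains $K$, and a real $\zeta\in C_0^\infty(K_1^\circ)$ equal to $1$ near
$K$. Unless stated otherwise, constants are uniform for potentials in $\mathcal Q(M)$.

\subsection{Causal and anticausal waves}

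Put $\Phi_\tau=e^{-\tau r}/r$. By the mean value theorem for $\Delta-\tau^2$, the Laplace
transform of $v_B$ outside $B$ is $c(\tau)\Phi_\tau$, where
$$
c(\tau)=\frac1\tau\int_0^\eta\lambda(\eta-\lambda)\sinh\tau\lambda\,d\lambda
=\frac{\eta e^{\tau\eta}}{2\tau^3}
\Big(1-e^{-2\tau\eta}-\frac{2(1-e^{-\tau\eta})^2}{\tau\eta}\Big).\eqno(2.2)
$$
Fix $\sigma\ge1$ so large that $\sigma^2\ge2M$ and the last factor has modulus at least
$1/2$ for $\re\tau\ge\sigma$.

Let $R_q(\tau):H^1(\Omega)'\to H^1(\Omega)$ be the inverse of $-\Delta+q+\tau^2$ with the
homogeneous Neumann condition. It is symmetric for $\la\cdot,\cdot\ra$, and it is
meromorphic in $\mathbb C$ by the analytic Fredholm theorem. For $\lambda\ge0$ we have
$|\lambda^2+\tau^2|\ge|\re\tau|\max(|\tau|,\lambda)$. The spectral theorem for $q=0$ and a
Neumann series therefore give
$$
|\tau|\,\|R_q(\tau)f\|_{L^2(\Omega)}+\|\nabla R_q(\tau)f\|_{L^2(\Omega)}
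\le C\|f\|_{L^2(\Omega)},\qquad|\re\tau|\ge\sigma.\eqno(2.3)
$$

Let $q_1,q_2\in\mathcal Q(M)$, and let $\rho\in H^{-1}(\R^3)$ be supported in $K$. We do
not assume that $\rho=q_1-q_2$. Define the meromorphic functions
$$
y(\tau)=-R_{q_2}(\tau)(q_2\Phi_\tau),\qquad U(\tau)=\Phi_\tau+y(\tau),\qquad
w(\tau)=-R_{q_1}(\tau)(\rho U(\tau)).
$$
Since $(-\Delta+q_2+\tau^2)U=0$, we have
$U\in W^{2,4}_{\rm loc}(\Omega)\subset C^1(\Omega)$, so $\rho U$ is well defined. On the
lines $|\re\tau|=\sigma$,
$$
|\tau|\,\|y\|_{L^2(\Omega)}+\|\nabla y\|_{L^2(\Omega)}
+\|y\|_{L^\infty(K_1)}+|\tau|^{-1}\|\nabla y\|_{L^\infty(K_1)}\le C,\eqno(2.4)
$$
$$
\|w\|_{L^2(\Omega)}+|\tau|^{-1}\|w\|_{H^1(\Omega)}\le C\|\rho\|_{-1}.\eqno(2.5)
$$
Indeed, the first two bounds in (2.4) follow from (2.3). If
$\zeta_1\in C_0^\infty(\Omega)$ equals $1$ near $K_1$, then
$$
\zeta_1y=-\frac{e^{-\tau|x|}}{4\pi|x|}*\big(q_2U+[\Delta,\zeta_1]y\big).
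$$
The Schwarz inequality gives the third bound. Then $q_2U$ is bounded, and
differentiation of the kernel gives the fourth. Consequently
$|\la\rho U,f\ra|\le C\|\rho\|_{-1}(\|\nabla f\|_{L^2}+|\tau|\|f\|_{L^2})$. Duality and
(2.3) give the first bound in (2.5), and testing the equation of $w$ with $\overline w$
gives the second. For $|\re\tau|\ge\sigma$ the same bounds hold with an extra factor
$e^{C|\re\tau|}$.

Let $a^\pm$, $A^\pm$ and $W^\pm$ be the inverse Laplace transforms of $y/\tau$, $U/\tau$
and $w/\tau$ along the line $\re\tau=\pm\sigma$. They vanish when $\pm t$ is large and
negative. Moreover
$$
A^\pm=\pm\frac{H(\pm s)}r+a^\pm,\qquad e^{\mp\sigma t}a^\pm\in H^1(\Omega\times\R),\qquad
e^{\mp\sigma t}W^\pm\in L^2(\Omega\times\R),
$$
and, with the homogeneous Neumann condition,
$$
(\Box+q_2)a^\pm=\mp q_2H(\pm s)/r,\qquad(\Box+q_1)W^\pm=-\rho A^\pm.\eqno(2.6)
$$
We put $y^+=\partial_ta^+$ and $w^+=\partial_tW^+$.

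If $\rho=q_1-q_2$, the Laplace transform of $u_{q_1}-u_{q_2}$ is $c(\tau)w(\tau)$. The
function $1/(\tau^3c(\tau))$ is bounded and holomorphic for $\re\tau\ge\sigma$, so it
defines a causal convolution operator which is bounded on $e^{\sigma t}L^2(\R)$. Since
$u_{q_1}-u_{q_2}$ vanishes for small $t$, we obtain
$$
\|w^+\|_{L^2(\partial\Omega\times]-\infty,T[)}\le Ce^{\sigma T}\mathcal D_T(q_1,q_2)
\qquad\text{if }\rho=q_1-q_2.\eqno(2.7)
$$

\begin{claim}{Lemma 2.1.}
{\rm(i)} The functions $a^\pm$ and $W^\pm$ vanish for $\pm s<0$.

{\rm(ii)} There exist $\epsilon_0>0$ and $C$ such that $|\nabla_{x,t}a^\pm|\le C$ for
$x\in K_1$, $|s|<\epsilon_0$.

{\rm(iii)} For large real $\tau$, the function $U(\tau)$ has no zero in $K_1$.
\end{claim}

\begin{pf}
We use finite propagation speed in the following form. Let $m$ be $1$-Lipschitz. If a
wave vanishes for large negative $t$, and satisfies the homogeneous equation and Neumann
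condition in $\{t<m(x)\}$, then it vanishes there. For distributions in $t$ with values in
$H^1(\Omega)$, this follows from the local energy inequality after mollifying in $t$.
Applying it to (2.6), with time reversed for the lower sign, gives (i).

For (ii), put $a(x,t)=\pm a^\pm(x,\pm t)$. This is the causal Neumann solution of
$(\Box+q_2)a=-q_2H(t\mp r)/r$. Let $b$ be the causal solution of the same equation in
$\R^3\times\R$. It is supported in $t\ge m(x)=\min_{z\in K}(\pm|z|+|x-z|)$. Hence $a=b$
for $t<\min_{x'\in\partial\Omega}(m(x')+|x-x'|)$. For $x\in K_1$ this minimum exceeds
$\pm r$ by at least
$$
\min\{|z-x'|+|x'-x|-|x-z|\mid x,z\in K_1,\ x'\in\partial\Omega\},
$$
which is positive because $K_1$ is convex and disjoint from $\partial\Omega$. So it
suffices to estimate $b$, which satisfies
$$
b(x,t)=-\int_K\frac{q_2(z)X(z,t-|x-z|)}{4\pi|x-z|}\,dz,\qquad X=\frac{H(t\mp r)}r+b.
\eqno(2.8)
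$$
Put $\ell_\pm(x,z)=|x-z|\pm(|z|-|x|)\ge0$. In the coordinates $r_1=|z|$, $r_2=|x-z|$ and
the angle $\vartheta$ about the axis through $0$ and $x$, we have
$dz=|x|^{-1}r_1r_2\,dr_1dr_2d\vartheta$. Therefore, if $F\ge0$ vanishes on
$]-\infty,0[$,
$$
\int_K\frac{F(\lambda-\ell_\pm(x,z))}{|x-z|}\,dz\le C\int_0^\lambda F,\qquad x\in K_1.
\eqno(2.9)
$$
Replace $H$ in (2.8) by a smooth nondecreasing $H_n$ with values in $[0,1]$ which
vanishes on $]-\infty,0]$. By (2.9), the equation and its $t$-derivatives are solvable by
iteration. The function $F(\lambda)=\sup_{x\in K_1}|\partial_tX(x,\lambda\pm r)|$ satisfies
$F(\lambda)\le CH_n'(\lambda)+C\int_0^\lambda F$. Gronwall's inequality gives
$\int_0^1F\le C$, and in particular $|X|\le C$ for $x\in K_1$, $t\mp r\le1$. Now
differentiate (2.8) in $x$ and $t$, and use (2.9) and the local integrability of
$|x-z|^{-2}$. This gives $|\nabla_{x,t}b|\le C$ on the same set, uniformly in $n$.
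Letting $H_n\to H$ proves (ii).

For $x\in K_1$ we now have $|a^+|\le Cs$ when $0<s<\epsilon_0$. Also
$e^{-\sigma t}a^+(x,\cdot)$ is bounded in $L^2(\R)$ by (2.4). Hence
$y(\tau)=\tau\int_r^\infty e^{-\tau t}a^+dt=O(\tau^{-1}e^{-\tau r})$ uniformly on $K_1$ as
$\tau\to\infty$. This proves (iii).
\end{pf}

\subsection{Uniqueness over the infinite time interval}

\begin{claim}{Proposition 2.1.}
Let $q_1,q_2\in\mathcal Q(M)$ and let $\rho\in H^{-1}(\R^3)$ be supported in $K$. If
$w(\tau)=0$ on a nonempty open set $\Gamma\subset\partial\Omega$ for all large real
$\tau$, then $\rho=0$.
\end{claim}

\begin{pf}
Suppose $\rho\ne0$ and let $R=\max\{|x|\mid x\in\supp\rho\}>0$. In this proof constants
may depend on $\rho$.

{\it Step 1: continuation.} By meromorphy, $w(\tau)=0$ on $\Gamma$ in {\it both}
half-planes $|\re\tau|\ge\sigma$. Also $\partial_\nu w=0$, and $\Omega\setminus K$ is
connected. Unique continuation gives $w=0$ in $\Omega\setminus K$. Extended by zero, $w$
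solves $(-\Delta+q_1+\tau^2)w=-\rho U$ in $\R^3$. Unique continuation in the connected set
$\{r>R\}$ then shows that $w(\tau)$ is supported in $K_R=K\cap\{r\le R\}$.

{\it Step 2: gluing.} Choose $\tau_0\ge\sigma$ by Lemma 2.1 (iii), and put $U_0=U(\tau_0)$
and $g=w(\tau_0)/U_0$. Then $g\in H^1(\R^3)$ is supported in $K_R$, and the equation of
$w(\tau_0)$ reads
$$
\rho=\Delta g+2\nabla g\cdot\nabla U_0/U_0-(q_1-q_2)g.\eqno(2.10)
$$
It follows that, for $|\re\tau|\ge\sigma$,
$$
(-\Delta+q_1+\tau^2)(w-gU)=2\nabla g\cdot(\nabla U-U\nabla U_0/U_0).
$$
Divide by $\tau$, invert the Laplace transform along the two lines, and subtract. With
$$
A=A^+-A^-=\frac1r+a^+-a^-,\qquad W=W^+-W^-,\qquad V=W-gA,
$$
we obtain
$$
(\Box+q_1)V=2\nabla g\cdot(\nabla A-A\nabla U_0/U_0).
$$
By (2.4), (2.5) and Step 1, $V$ belongs to $L^2_{\rm loc}(\R^4)$ and is supported in
$K_R\times\R$. The jumps of $A^+$ and $A^-$ have cancelled: by Lemma 2.1, $A$ is Lipschitz
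for $x\in K_1$, $|s|<\epsilon_0$, and $A=1/r$ on $s=0$. Thus
$$
|(\Box+q_1)V|\le C|\nabla g(x)|\qquad\text{for }|s|<\epsilon_0.\eqno(2.11)
$$

{\it Step 3: regularity and the trace on the cone.} Let $Z=\{r=t=R\}$. By (2.11),
$\Box V\in L^2$ near $Z$. Hence the covectors at which $V$ is not microlocally $H^1$ are
characteristic, and they form a set invariant under the bicharacteristic flow
\cite[Theorems 18.1.31 and 26.1.4]{H}. Every light ray through a point of $Z$ enters
$\{r>R\}$ immediately in at least one direction, and $V=0$ there. Therefore
$V\in H^1(\mathcal N)$, where $\mathcal N=\{x\in S,\ |s|<d_0\}$, $S=\{|r-R|<d_0\}$ and
$d_0>0$ is small. Also $W=V+gA\in H^1(\mathcal N)$.

In the coordinates $(x,s)$, (2.1) and (2.6) give
$$
2\partial_sLW^+=\Delta W^+-q_1W^+-\rho A^+\in L^2(]-d_0,d_0[;H^{-2}(S)).
$$
So $LW^+$ is continuous in $s$ with values in $H^{-2}(S)$. It vanishes for $s<0$ and
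equals $LW$ for $s>0$. Hence $L(W|_{s=0})=0$, that is, $rW|_{s=0}$ is independent of $r$ in
$S$. Since it vanishes for $r>R$, it is zero. We conclude that
$$
V(x,r)=-g(x)/r,\qquad x\in S.\eqno(2.12)
$$

{\it Step 4: a Carleman estimate.} Let $\psi=r-R-s^2/(4R)$. On $Z$ we have $d\psi=dr$,
which is noncharacteristic. The null vectors annihilated by $d\psi$ are the multiples of
$(e,1)$ with $|e|=1$, $e\perp x$. On such a vector the Hessian of $\psi$ equals
$1/R-1/(2R)>0$. So the level surfaces of $\psi$ are strongly pseudoconvex near $Z$. By
\cite[Proposition 28.3.3 and Theorem 28.2.3]{H}, if $\kappa$ is large,
$\varphi=e^{\kappa\psi}$ and $d_0$ is small, then
$$
\lambda\int e^{2\lambda\varphi}(|\nabla_{x,t}X|^2+\lambda^2|X|^2)\,dxdt
\le C\int e^{2\lambda\varphi}|\Box X|^2\,dxdt\eqno(2.13)
$$
for all $X\in C_0^\infty(\mathcal N)$ and all large $\lambda$. Multiply the identity
$$
2\re\big(\overline{X_t}(\Box X+X)\big)=\partial_t(|\nabla_{x,t}X|^2+|X|^2)
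-2\re\nabla\cdot(\overline{X_t}\nabla X)
$$
by $e^{2\lambda\varphi}$ and integrate over $s>0$. Write $X_0(x)=X(x,r)$ and
$\varphi_0=e^{\kappa(r-R)}$. The flux through $s=0$ is $|\nabla X_0|^2+|X_0|^2$, and the
volume terms are controlled by (2.13). Absorbing the potential, we get
$$
\int e^{2\lambda\varphi_0}(|\nabla X_0|^2+|X_0|^2)\,dx
\le C\int e^{2\lambda\varphi}|(\Box+q_1)X|^2\,dxdt.\eqno(2.14)
$$
By mollification, (2.14) holds for every $X\in H^1$ with compact support in $\mathcal N$
and $\Box X\in L^2$.

Take $d>0$ so small that $\Sigma=\{\psi\ge-2d,\ r\le R\}\subset\mathcal N$. Apply (2.14) to
$X=\chi_0(\psi)V$, where $\chi_0$ is smooth, equal to $1$ on $[-d,\infty[$ and to $0$ on
$]-\infty,-2d]$. On $\Sigma$ we have $\varphi\le\varphi_0-c_0s^2$ with $c_0>0$. On the
support of $[\Box,\chi_0(\psi)]V$, and wherever $r\le R-d$, we have
$\varphi\le e^{-\kappa d}$. Thus, by (2.11) and (2.12), the quantity
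$G=\int_{r>R-d}e^{2\lambda\varphi_0}(|\nabla g|^2+|g|^2)dx$ satisfies
$$
G\le C\lambda^{-1/2}G+C\exp(2\lambda e^{-\kappa d}).
$$
Letting $\lambda\to\infty$ gives $g=0$ for $r>R-d$. By (2.10), $\rho=0$ there. This
contradicts the definition of $R$.
\end{pf}

\noindent{\bf Remark 2.1.} The outer boundary is essential in Steps 1 and 2. In $\R^3$ the
continuation of the outgoing resolvent to $\re\tau<0$ is not the anticausal resolvent,
and the second wave is not available.

\subsection{A decomposition formula}

From now on only the causal wave is used. We test it against solutions of a Goursat
problem. Let $h\in C_0^\infty(K_1^\circ)$. There exists $v\in C^\infty(\R^4)$ such that
$$
\Box v=0\ \text{ for }s\ge0,\qquad v(x,r)=h(x),\qquad v=0\ \text{ for }s<-1.
$$
To construct it, put $h_0=h$ and solve $2Lh_{j+1}=\Delta h_j$ with $h_{j+1}=0$ near the
origin. Let $\tilde v$ be a Borel sum of $\sum h_js^j/j!$, supported in $|s|\le1$ and away
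from $x=0$. By (2.1), $H(s)\Box\tilde v$ is smooth. Subtract its retarded potential, which
is supported in $s\ge0$, from $\tilde v$.

Since $\Box(H(s)v)=2(Lh)\delta(s)$, we have
$$
H(s)v(x,t)=\int\frac{Lh(z)\,\delta(t-|z|-|x-z|)}{2\pi|x-z|}\,dz.\eqno(2.15)
$$
In particular $H(s)v$ is linear in $h$, and $v=0$ on
$\overline\Omega\times[T_1-1,\infty[$, where
$$
T_1=1+\max\{|z|+|x-z|\mid z\in K_1,\ x\in\overline\Omega\}.
$$
The energy identity in the cone is
$\int_{r<t}|\nabla_{x,t}v(x,t)|^2dx=\int_{r<t}|\nabla h|^2dx$. Hence, for
$Q=\{x\in\Omega,\ r<t<T_1\}$,
$$
\|v\|_{H^1(Q)}\le C\|h\|_{H^1},\eqno(2.16)
$$
and the same holds on every bounded open subset of $\{s>0\}$.

If $\partial\Omega$ is smooth, we use Tataru's trace theorem \cite{Ta}: the conormal
derivative of an $H^1_{\rm loc}$ solution of the wave equation has an $L^2_{\rm loc}$ trace
on any smooth timelike hypersurface, with the corresponding estimate. The function
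$H(s)v$ is such a solution for $x\notin K_1$. So in this case
$$
\|H(s)\partial_\nu v\|_{L^2(\partial\Omega\times]0,T_1[)}\le C\|h\|_{H^1}.\eqno(2.17)
$$

Fix a smooth $\chi$ equal to $1$ on $]-\infty,1]$ and to $0$ on $[2,\infty[$. Put
$\chi_\epsilon=\chi(s/\epsilon)$ for $0<\epsilon<\epsilon_0/2$.

\begin{claim}{Proposition 2.2.}
Let $\rho\in L^\infty$ be supported in $K$, and assume that the trace of $w^+$ belongs to
$L^2(\partial\Omega\times]-\infty,T_1[)$. Then
$$
\la\rho,h/r\ra+J_\epsilon(h)+E_\epsilon(h)=\mathcal R(h),\eqno(2.18)
$$
where
$$
J_\epsilon(h)=\int_Q\rho\,y^+\chi_\epsilon v\,dxdt,\qquad
E_\epsilon(h)=\int_Q\rho\,y^+(1-\chi_\epsilon)v\,dxdt,
$$
$$
\mathcal R(h)=\int_Qq_1W^+\partial_tv\,dxdt
-\int_0^{T_1}\!\!\int_{\partial\Omega}w^+H(s)\partial_\nu v\,dSdt.
$$
\end{claim}

\begin{pf}
By (2.6), $(\Box+q_1)w^+=-\rho(\delta(s)/r+y^+)$ and $\partial_\nu w^+=0$. Test this
equation with $v$, which has compact support in $\overline\Omega\times\R$, and use Green's
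formula. The term $\la w^+,\Box v\ra=-\int W^+\partial_t\Box v$ vanishes, because
$W^+\in L^2_{\rm loc}$ is supported in $s\ge0$. The remaining terms give (2.18).
\end{pf}

\subsection{Estimating each term of the decomposition formula}

We begin with the contribution from a neighbourhood of the first wave front.

\begin{claim}{Lemma 2.2.}
We have
$$
|J_\epsilon(h)|\le C\|\rho\|_{-1}
\big(\epsilon^{1/2}\|h\|_{H^1}+\epsilon^{-1/2}\|v\|_{L^2(Q)}\big).
$$
\end{claim}

\begin{pf}
We have $J_\epsilon(h)=\la\rho,\zeta I\ra$ with
$I(x)=\int(\partial_ta^+)\chi_\epsilon v\,dt$. Integration by parts in $t$ gives
$$
\nabla I=\int\big(\partial_ta^+\,\nabla(\chi_\epsilon v)
-\nabla a^+\,\partial_t(\chi_\epsilon v)\big)dt.
$$
The integrals extend over $0<s<2\epsilon$. By Lemma 2.1 (ii) and the Schwarz inequality,
$\|\zeta I\|_{H^1}\le C\epsilon^{1/2}\|\chi_\epsilon v\|_{H^1(Q)}$. Now use (2.16).
\end{pf}

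The term $E_\epsilon$ contains the reflected waves, for which we have no pointwise bound.
Let $\Pi_\mu$, $\mu=1,2,4,\dots$, be the usual Littlewood--Paley operators on $\R^3$. Their
sum is the identity, their kernels $\pi_\mu$ are radial, and for $\mu\ge2$ the symbol of
$\Pi_\mu$ is supported in $\mu/2\le|\xi|\le2\mu$. Put
$$
\|\rho\|_*^2=\sum_\mu\mu^{-5}\|\Pi_\mu\rho\|_{L^\infty}^2.
$$
This norm measures concentration of $\rho$ at points. Bernstein's inequality gives
$\|\rho\|_*\le C\|\rho\|_{-1}$.

\begin{claim}{Lemma 2.3.}
{\rm(i)} We have
$|E_\epsilon(h)|\le C_\epsilon\|\rho\|_{-1}\|h\|_{W^{1,1}}^{1/2}\|h\|_{W^{3,1}}^{1/2}$.

{\rm(ii)} For every $\theta>0$,
$$
|E_\epsilon(h)|\le\big(\theta\|\rho\|_{-1}
+C_{\epsilon,\theta}(\|\rho\|_{-2}+\|\rho\|_*)\big)\|h\|_{H^1}.
$$
\end{claim}

\begin{pf}
Put $\zeta_2=\zeta(x)\chi(t-T_1)(1-\chi_\epsilon)\in C_0^\infty(\Omega\times\R)$, and
$$
\alpha=\zeta_2y^+,\qquad\beta=\zeta(1-\chi_{\epsilon/2})v.
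$$
Let $\alpha_k$ and $\beta_k$ be their Fourier transforms in $t$. Then
$$
E_\epsilon(h)=\int\rho\alpha\beta\,dxdt
=\frac1{2\pi}\int_\R\la\rho,\alpha_k\beta_{-k}\ra\,dk.\eqno(2.19)
$$
For $f\in H^2(\R^3)$ define
$$
[f]_k=\|(-\Delta+(1+ik)^2)f\|_{L^2}
=(2\pi)^{-3/2}\big\|\la|\xi|-k\ra\la|\xi|+k\ra\hat f\,\big\|_{L^2}.\eqno(2.20)
$$
This norm is even in $k$ and dominates $\|f\|_{H^1}+\la k\ra\|f\|_{L^2}$ up to a constant.
We claim that
$$
\sup_k\,[\alpha_k]_k\le C_\epsilon,\qquad
\int_\R[\beta_k]_k^2\,dk\le C_\epsilon\|h\|_{H^1}^2.\eqno(2.21)
$$
The second bound follows from
$\|\beta\|_{H^1}+\|\Box\beta\|_{L^2}\le C_\epsilon\|h\|_{H^1}$, a consequence of (2.16).
For the first, write
$$
\alpha_k=\frac1{2\pi}\int_\R b_{k-k'}\,y(\sigma+ik')\,dk',
$$
where $b_k$ is the Fourier transform in $t$ of $e^{\sigma t}\zeta_2$. The norm
$\|b_k\|_{C^2}$ decreases rapidly in $k$. We have $(-\Delta+\tau^2)y=-q_2U$ and
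$|(1+ik)^2-(\sigma+ik')^2|\le C\la k-k'\ra^2\la k'\ra$. So (2.4) gives
$$
[b_{k-k'}\,y(\sigma+ik')]_k\le C\la k-k'\ra^2\|b_{k-k'}\|_{C^2},
$$
which proves (2.21). Statement (ii) follows from (2.19), (2.21) and Lemma A.1 in the
Appendix.

For (i), formula (2.15) gives
$$
\beta_k(x)=\zeta(x)\int Lh(z)\,\frac{1-\chi(2\ell_+(x,z)/\epsilon)}{2\pi|x-z|}\,
e^{-ik(|z|+|x-z|)}\,dz,
$$
where $\ell_+(x,z)=|z|+|x-z|-|x|$. On the support of the integrand, $x,z\in K_1$ and
$\ell_+\ge\epsilon/2$. Thus $z$ stays away from the segment $[0,x]$, so both $|x-z|$ and
$|\nabla_z(|z|+|x-z|)|$ have positive lower bounds. Estimating directly, or after two
integrations by parts, we get
$$
\|\beta_k\|_{L^\infty}+\la k\ra^{-1}\|\nabla\beta_k\|_{L^\infty}
\le C_\epsilon\min(\|h\|_{W^{1,1}},\,k^{-2}\|h\|_{W^{3,1}}).
$$
By (2.21), $\|\alpha_k\beta_{-k}\|_{H^1}$ obeys the same bound. Integration in $k$ proves
(i).
\end{pf}

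We now consider sequences $q_{1,n},q_{2,n}\in\mathcal Q(M)$ and $\rho_n\in L^\infty$, with
$\supp\rho_n\subset K$, such that
$$
q_{j,n}\to q_j\ \text{ weakly$^*$ in }L^\infty,\qquad
\rho_n\to\rho\ \text{ weakly in }H^{-1}(\R^3).\eqno(2.22)
$$
The corresponding objects carry the index $n$. For each fixed $\tau$ with
$\re\tau\ge\sigma$,
$$
w_n(\tau)\to w(\tau)\quad\text{weakly in }H^1(\Omega)\text{ and strongly in }L^2(\Omega).
\eqno(2.23)
$$
Indeed, $y_n(\tau)$ is bounded in $H^1(\Omega)$ and in $W^{2,4}_{\rm loc}(\Omega)$, and
$w_n(\tau)$ is bounded in $H^1(\Omega)$. Along subsequences both converge in $L^2(\Omega)$,
and $U_n(\tau)$ converges in $C^1(K_1)$. We can therefore pass to the limit in their
equations, and the limit equations are uniquely solvable.

\begin{claim}{Proposition 2.3.}
Assume {\rm(2.22)} with $\rho=0$. Assume also that the norms
$\|w_n^+\|_{L^2(\partial\Omega\times]-\infty,T_1[)}$ all vanish, or that they tend to $0$
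and $\partial\Omega$ is smooth. Then $\|\rho_n\|_{-1}\to0$.
\end{claim}

\begin{pf}
By (2.5), (2.23), Plancherel's theorem and dominated convergence, $W_n^+\to0$ in $L^2(Q)$.
Let $h_n\in C_0^\infty(K_1^\circ)$ tend to $0$ weakly in $H^1$. Then
$\mathcal R_n(h_n)\to0$ by (2.16) and, in the smooth case, (2.17). The corresponding
functions $v_n$ tend to $0$ in $L^2(Q)$ by (2.16) and Rellich's theorem. Thus (2.18) and
Lemma 2.2 give
$$
\limsup_{n\to\infty}|\la\rho_n,h_n/r\ra+E_{\epsilon,n}(h_n)|\le C\epsilon^{1/2},
\eqno(2.24)
$$
with $C$ independent of $\epsilon$. We use this twice.

First we exclude concentration at points. Put
$e_{n,\mu}=\mu^{-5/2}\|\Pi_\mu\rho_n\|_{L^\infty}$. The sums $\sum_\mu e_{n,\mu}^2$ are
bounded. Since the supports lie in $K$, we have $\|\rho_n\|_{-2}\to0$, and hence
$e_{n,\mu}\to0$ for each $\mu$. Let $x_{n,\mu}$ be a maximum point of $|\Pi_\mu\rho_n|$, and
set
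$$
h_{n,\mu}(x)=\mu^{-5/2}\,r\,\zeta(x)\,\pi_\mu(x-x_{n,\mu}).
$$
Then $|\la\rho_n,h_{n,\mu}/r\ra|=e_{n,\mu}$ and
$\|h_{n,\mu}\|_{W^{j,1}}\le C\mu^{j-5/2}$ for $j=1,3$. Choose a finite sum
$h_n=\sum_\mu c_{n,\mu}h_{n,\mu}$, with $|c_{n,\mu}|=e_{n,\mu}$, such that
$\la\rho_n,h_n/r\ra\ge\frac12\|\rho_n\|_*^2$. By almost orthogonality of the kernels,
$h_n$ is bounded in $H^1$. Also $\|h_n\|_{L^2}\le C\sum_\mu e_{n,\mu}/\mu\to0$. By
linearity and Lemma 2.3 (i),
$$
|E_{\epsilon,n}(h_n)|\le C_\epsilon\sum_\mu\mu^{-1/2}e_{n,\mu}\longrightarrow0.
$$
As $\epsilon$ is arbitrary, (2.24) yields $\|\rho_n\|_*\to0$.

Next choose $\tilde\rho_n\in C_0^\infty(\R^3)$ with
$\|\tilde\rho_n-\overline{\rho_n}\|_{-1}\to0$, and take
$h_n=r\zeta(1-\Delta)^{-1}\tilde\rho_n$. Then $h_n\to0$ weakly in $H^1$ and
$\la\rho_n,h_n/r\ra=\|\rho_n\|_{-1}^2+o(1)$. Since $\|\rho_n\|_{-2}+\|\rho_n\|_*\to0$,
Lemma 2.3 (ii) gives $E_{\epsilon,n}(h_n)\to0$. Now (2.24) yields $\|\rho_n\|_{-1}\to0$.
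\end{pf}

\subsection{Proof of Theorem 1.1}

For (iii), take $\rho=q_1-q_2$. Then $c(\tau)w(\tau)=0$ on $\Gamma$ for large $\tau$, and
Proposition 2.1 applies.

We prove (i) and (ii) together. If one of them fails, then for each $n$ there are
distinct $q_{1,n},q_{2,n}\in\mathcal Q(M)$ with
$$
\mathcal D_n(q_{1,n},q_{2,n})\le n^{-1}e^{-\sigma n}\|q_{1,n}-q_{2,n}\|_{-1}.
$$
In case (i) we may take the left-hand side to be zero. Put
$$
\rho_n=(q_{1,n}-q_{2,n})/\|q_{1,n}-q_{2,n}\|_{-1}.
$$
By (2.7) and the linearity of $w$ in $\rho$,
$$
\|w_n^+\|_{L^2(\partial\Omega\times]-\infty,n[)}\le C/n,\eqno(2.25)
$$
and in case (i) this norm is zero. Passing to a subsequence, we may assume (2.22). Since
$\|\rho_n\|_{-1}=1$, Proposition 2.3 shows that $\rho\ne0$.

Let $\tau>\sigma$ be real and put $\vartheta_n(t)=\chi(t-n+2)$. On $\partial\Omega$, with
pairings in $t$,
$$
w_n(\tau)=\la w_n^+,e^{-\tau t}\vartheta_n\ra
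+\la e^{-\sigma t}w_n^+,e^{-(\tau-\sigma)t}(1-\vartheta_n)\ra.
$$
The first term tends to $0$ in $L^2(\partial\Omega)$ by (2.25), since $w_n^+=0$ for $t<0$.
So does the second, because $e^{-\sigma t}w_n^+$ is bounded in $H^{-2}(\R;H^1(\Omega))$ by
(2.5). By (2.23), $w(\tau)=0$ on $\partial\Omega$ for all $\tau>\sigma$. Proposition 2.1
gives $\rho=0$, a contradiction. This completes the proof of Theorem 1.1.

\medskip\noindent{\bf Remark 2.2.} If $\partial\Omega$ is smooth, finite energy solutions
with $L^2$ source and zero Neumann data have boundary traces in $H^{2/3}_{\rm loc}$
\cite{Ta}. Applied to $e^{\tau t}y(\tau)$, this gives
$\|y(\tau)\|_{L^2(\partial\Omega)}=O(|\tau|^{-2/3})$ on $\re\tau=\sigma$. Since
$\tau^3c(\tau)$ is bounded on that line, $\mathcal D_T$ is finite.

\subsection{Proof of Corollaries}

The first statement of Corollary 1.1 is immediate. For the second, the volume in
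question is at most $M\|q_1-q_2\|_{L^1}$. Mollification at a scale $\epsilon\le1$ gives
$$
\|q_1-q_2\|_{L^1}\le C(\epsilon+\epsilon^{-1}\|q_1-q_2\|_{-1}).
$$
Optimize in $\epsilon$ and use (1.3).

In Corollary 1.2 the function $\sqrt\gamma\,u$ solves (1.1) with
$q=\Delta\sqrt\gamma/\sqrt\gamma$, and it has the same boundary data as $u$. These
potentials lie in one class $\mathcal Q(M')$. If $\gamma_1$ and $\gamma_2$ give the same
data, they give the same $q$ by Theorem 1.1 (i). Then $\sqrt{\gamma_1}-\sqrt{\gamma_2}$ is a
compactly supported solution of $(-\Delta+q)f=0$, and it vanishes by unique continuation.

\section{Conclusion}

The Neumann data (1.2) let a spherical front enter the body undisturbed, while the
boundary keeps the scattered wave inside. The first property fixes the values of the wave
on a light cone. The second makes the anticausal wave accessible from the same record.
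Together they allow one experiment to determine an arbitrary bounded potential in $K$.

The proof leaves three questions. It gives no explicit observation time, and it does not
decide whether that time can be independent of $M$. It does not treat a potential
surrounding an impenetrable obstacle, which casts a shadow on the cone. Finally, it does
not treat an unknown wave speed, for which the causal and anticausal fronts need not
coincide.

\section{Appendix}

We prove the estimate used in Lemma 2.3 (ii). Here $\|\cdot\|_{L^p}$ is taken over $\R^3$
unless stated otherwise, and $[\,\cdot\,]_k$ is defined by (2.20).

\begin{claim}{Lemma A.1.}
Let $\rho\in L^2(\R^3)$ be supported in $K$. Let $\alpha_k,\beta_k\in H^2(\R^3)$ depend
measurably on $k\in\R$. Assume that $[\alpha_k]_k\le1$ and that $N(k)=[\beta_k]_k$ satisfies
$\int N^2dk\le1$. Then, for all small $\theta>0$,
$$
\int_\R|\la\rho,\alpha_k\beta_k\ra|\,dk
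\le C\theta\|\rho\|_{-1}+C_\theta(\|\rho\|_{-2}+\|\rho\|_*),\eqno({\rm A}.1)
$$
where $C$ is independent of $\theta$.
\end{claim}

We use two known results on $\mathcal Eg(x)=\int_{S^2}e^{ix\cdot e}g(e)\,dS(e)$. The first
is the Stein--Tomas estimate \cite[Chapter IX]{S},
$$
\|\mathcal Eg\|_{L^4}\le C\|g\|_{L^2(S^2)}.\eqno({\rm A}.2)
$$
The second is the bilinear restriction estimate \cite[Section 9]{T},
\cite[Theorem 1.1]{L}. Let $g$ and $g'$ be supported in sets $\omega,\omega'\subset S^2$
with $\dist(\omega,\omega')>0$ and $\dist(\omega,-\omega')>0$. Then, for $p>5/3$,
$$
\|\mathcal Eg\,\mathcal Eg'\|_{L^p}
\le C_{p,\omega,\omega'}\|g\|_{L^2(S^2)}\|g'\|_{L^2(S^2)}.\eqno({\rm A}.3)
$$
After a finite subdivision the two sets are small separated pieces of one graph with
definite Hessian, which is the form treated in \cite{L}.

\medskip\noindent{\it Proof of Lemma A.1.}
By symmetry we consider $k>0$. Put $\Lambda=\theta^{-2}$ and $k_0=\theta^{-4}$. Since $H^2$
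is an algebra, the range $k\le k_0$ contributes at most $C_\theta\|\rho\|_{-2}$. From now on
$k>k_0$, so that $\Lambda\le\theta^2k$.

{\it Step 1: reduction to the sphere $|\xi|=k$.} Write $f=f^{(0)}+f^{(1)}+f^{(2)}$ by
restricting $\hat f$ to the three sets
$$
\big||\xi|-k\big|\le\Lambda;\qquad\big||\xi|-k\big|>\Lambda,\ |\xi|\le2k;\qquad|\xi|>2k.
$$
On the sphere of radius $\lambda$, (A.2) holds with constant $C\lambda^{1/4}$. Polar
coordinates, (2.20) and the Schwarz inequality in $\lambda$ give
$$
\|f^{(0)}\|_{L^4}\le Ck^{-3/4}[f]_k,\qquad\|f^{(1)}\|_{L^4}\le C\theta k^{-3/4}[f]_k.
\eqno({\rm A}.4)
$$
The gradients of these two pieces obey the same bounds with an extra factor $k$. For
$|\xi|>2k$ the weight in (2.20) is comparable to $|\xi|^2$. Using $H^{3/4}\subset L^4$ and
$\|f\|_{L^\infty}\le\|\hat f\|_{L^1}$, we obtain
$$
k\|f^{(2)}\|_{H^1}+k^{5/4}\|f^{(2)}\|_{L^4}+k^{-1/4}\|\nabla f\|_{L^4}+\|f\|_{L^\infty}
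\le C[f]_k.
$$
Hence each product containing $\alpha_k^{(2)}$ or $\beta_k^{(2)}$ has $H^1$ norm at most
$Ck^{-1}N(k)$. These products contribute at most $Ck_0^{-1/2}\|\rho\|_{-1}$.

Next, suppose that $\|F_k\|_{L^2}\le k^{-3/2}N(k)$ and that $\hat F_k$ is supported in a
radial set $S_k$. The Schwarz inequality and Fubini's theorem give
$$
\int_{k_0}^\infty|\la\rho,F_k\ra|\,dk\le C\Big(\int|\hat\rho(\xi)|^2
\int_{\{k>k_0\,\mid\,\xi\in S_k\}}k^{-3}\,dk\,d\xi\Big)^{1/2}.\eqno({\rm A}.5)
$$
For $S_k=\{|\xi|\le4k\}$ the inner integral is $O(\la\xi\ra^{-2})$. By (A.4), the
remaining products containing $\alpha_k^{(1)}$ or $\beta_k^{(1)}$ contribute at most
$C\theta\|\rho\|_{-1}$. Only $\alpha_k^{(0)}\beta_k^{(0)}$ is left.

{\it Step 2: nearly parallel directions.} Partition $S^2$ into finitely many cells
$\omega$ of diameter at most $\theta$, so that each cap of radius $3\theta$ meets a bounded
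number of cells. Split $\alpha_k^{(0)}=\sum\alpha_k^\omega$ and
$\beta_k^{(0)}=\sum\beta_k^\omega$ according to the direction of $\xi$. These
decompositions are orthogonal for $[\,\cdot\,]_k$.

Let $F_k$ be the sum of $\alpha_k^\omega\beta_k^{\omega'}$ over the pairs with
$\dist(\omega,\omega')\le\theta$ or $\dist(\omega,-\omega')\le\theta$. Each cell has a
bounded number of partners, so (A.4) gives $\|F_k\|_{L^2}\le Ck^{-3/2}N(k)$. Moreover
$\hat F_k$ is supported in
$$
S_k=\big\{\big||\xi|-2k\big|\le C\theta^2k\big\}\cup\{|\xi|\le C\theta k\}.
$$
For this set the inner integral in (A.5) is $O(\theta^2\la\xi\ra^{-2})$. These pairs
therefore contribute at most $C\theta\|\rho\|_{-1}$.

{\it Step 3: transversal directions.} Fix one of the remaining pairs and put
$F_k=\alpha_k^\omega\beta_k^{\omega'}$. Its Fourier support lies in
$\theta k/2\le|\xi|\le4k$. Thus
$$
\la\rho,F_k\ra=\sum_{\theta k/4\le\mu\le8k}\int(\Pi_\mu\rho)F_k\,dx,\eqno({\rm A}.6)
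$$
and the number of terms is bounded in terms of $\theta$. Let $\mathcal B$ be a fixed ball
containing the $1$-neighbourhood of $K$. The rapid decay of $\pi_\mu$ gives
$\|\Pi_\mu\rho\|_{L^2(\R^3\setminus\mathcal B)}\le C\|\rho\|_{-2}$. By (A.4), the integrals
over $\R^3\setminus\mathcal B$ contribute at most $C_\theta\|\rho\|_{-2}$ to (A.1).

On $\mathcal B$, write $\xi=\lambda e$ with $e\in S^2$, and expand
$\exp(i(\lambda-k)x\cdot e)$ in powers of $x$. With multi-indices $j$, this gives
$$
\alpha_k^\omega(x)=\sum_j\frac{x^j}{j!}(\mathcal Eg_j)(kx),\qquad
g_j(e)=\frac{e^j}{(2\pi)^3}\int_{k-\Lambda}^{k+\Lambda}
(i(\lambda-k))^{|j|}\,\widehat{\alpha_k^\omega}(\lambda e)\,\lambda^2d\lambda,
$$
where $e^j=e_1^{j_1}e_2^{j_2}e_3^{j_3}$. The function $g_j$ is supported in $\omega$, and
$$
\|g_j\|_{L^2(S^2)}\le C\Lambda^{|j|+1/2}k\|\alpha_k\|_{L^2}
\le C\Lambda^{|j|+1/2}[\alpha_k]_k.
$$
Expand $\beta_k^{\omega'}$ in the same way. Applying (A.3) with $p=7/4$ and summing the
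series, we get
$$
\|F_k\|_{L^{7/4}(\mathcal B)}\le C_\theta k^{-12/7}N(k).
$$
Put $d_\mu=\mu^{-1}\|\Pi_\mu\rho\|_{L^2}$ and $b_\mu=\mu^{-5/2}\|\Pi_\mu\rho\|_{L^\infty}$.
Interpolation gives
$\|\Pi_\mu\rho\|_{L^{7/3}}\le\mu^{17/14}d_\mu^{6/7}b_\mu^{1/7}$. Hence the integrals over
$\mathcal B$ in (A.6) contribute at most
\begin{align*}
C_\theta\int_{k_0}^\infty k^{-1/2}N(k)\sum_{\theta k/4\le\mu\le8k}d_\mu^{6/7}b_\mu^{1/7}\,dk
&\le C_\theta\Big(\sum_\mu d_\mu^{12/7}b_\mu^{2/7}\Big)^{1/2}\\
&\le C_\theta\|\rho\|_{-1}^{6/7}\|\rho\|_*^{1/7}.
\end{align*}
Sum over the finitely many pairs and apply Young's inequality. This proves (A.1).
\hfill$\Box$

\end{document}
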